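\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}

\begin{document}

\title{Cosine sums with few sign changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a set of $N$ non-negative integers, with $N$ large. Then $\sum_{n \in A} \cos nt$ changes sign at least
\[ c\,(\log N)^{6/5}(\log\log N)^{-5} \]
times in a period, where $c>0$ is absolute.

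Littlewood asked in 1968 how few zeros such a sum can have, and the best lower bound in the literature is $(\log\log N)^{1-o(1)}$. The proof is an induction on spectral norm of the kind used by Green and Sanders for boolean functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a set of $N$ non-negative integers and put
\[ f_A(t) := \sum_{n \in A} \cos nt. \]
Write $Z(N)$ for the least number of zeros that such a sum can have in a period. The following is Problem 22 in Littlewood's collection \cite{Li}.

\begin{question}\label{q}
How large is $Z(N)$?
\end{question}

Littlewood suggested that the answer might be $N-1$, or not much less. This was disproved by Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL}. Their construction was refined by Konyagin \cite{K2} and by Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS}, who obtained $Z(N) \ll (N \log N)^{2/3}$.

Lower bounds have come more slowly. That $Z(N) \to \infty$ was proved independently by Erd\'elyi \cite{E1} and Sahasrabudhe \cite{Sa}, the latter with the bound $(\log\log\log N)^{1/2-o(1)}$. Erd\'elyi \cite{E2} raised the exponent to $1-o(1)$, and Bedert \cite{Be} then showed that
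\[ Z(N) \geq (\log\log N)^{1-o(1)}. \]

The connection with spectral norms can be seen in the simplest case.

\begin{proposition}[Sums of constant sign]
If $f_A$ never changes sign then $N$ is bounded by an absolute constant.
\end{proposition}

\begin{proof}
The mean value of $|f_A|$ equals that of $f_A$, which is at most $1$. By the theorem of Konyagin \cite{K1} and McGehee, Pigno and Smith \cite{MPS}, it is also at least $c \log N$.
\end{proof}

\emph{Remark.} This argument does not survive even two sign changes. The sum
\[ \sum_{k=0}^{2n-1} (-1)^k \cos (2k+1)t = \frac{1-\cos 4nt}{2\cos t} \]
has only two, and its $L^1$-norm is of order $\log n$. Almost all of the norm sits near the sign changes, where it is produced by a long periodic stretch of coefficients. The example also shows that a lower bound for $Z(N)$ has to use the positivity of the coefficients.

Our result is the following.

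\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $c>0$ such that, for every set $A$ of $N \geq 3$ non-negative integers with $N$ sufficiently large, $f_A$ changes sign at least $c(\log N)^{6/5}(\log\log N)^{-5}$ times in a period. In particular
\[ Z(N) \gg \frac{(\log N)^{6/5}}{(\log\log N)^{5}}. \]
\end{theorem}

\emph{Remarks.} This improves on \cite{Be} by more than an exponential, and shows that $Z(N)/\log N \to \infty$. It is not a complete answer to Question \ref{q}: we do not determine the order of $Z(N)$, and we have no reason to think that $6/5$ is the right exponent.

The method comes from the work of Green and Sanders \cite{GS} on boolean functions. They treat the spectral norm as a finite resource. At each step they remove part of the spectrum, and although the pieces are no longer integer-valued, enough integrality remains to show that a non-zero piece has norm at least $1/2$. The process must therefore stop. We do not use their theorem, but we follow this plan.

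Suppose that $f_A$ has $d$ sign changes. Once their neighbourhoods are suppressed, the coefficient sequence has spectral norm at most about $\sqrt{d}$. Using this we show in \S\ref{sec4} that the sequence is piecewise periodic, with $\exp(d^{1/2+o(1)})$ breaks. We then remove parts of the spectrum by multiplying by polynomials with constant term $1$. This destroys the integrality of most coefficients, but not of one that follows a long run of zeros. It follows (\S\S\ref{sec5} and \ref{sec7}) that each range of scales containing many breaks uses up a fixed amount of the norm, so that there are at most about $\sqrt{d}$ such ranges. On the other hand, an analysis of $f_A$ near $t=0$ (\S\ref{sec6}) shows that every range of $d^{1/3+o(1)}$ dyadic scales, up to about $N$, contains many breaks. Hence $\log N \leq d^{5/6+o(1)}$.

Several ingredients are borrowed. The division of the problem into a proof of piecewise periodicity and a study of the piecewise periodic case is that of \cite{E1,Sa,Be}. So are the use of Littlewood's $L^1$ inequality and of a polynomial vanishing at the sign changes. In \cite{Be} the period is bounded by $\exp(d^{1+o(1)})$ and the number of breaks by $\exp\exp(d^{1+o(1)})$, and we also take from there the device of averaging over a period. The functional on which we induct is that of Szeg\H{o}'s extremal problem \cite{Sz}. Other debts are noted where they arise.

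\section{Notation}

We write $\T = \R/\Z$ and $e(\theta) = e^{2\pi i\theta}$. Norms of functions on $\T$ are taken with respect to Lebesgue measure, and $\widehat{g}(k) := \int g(\theta)e(-k\theta)\,d\theta$. Thus $\|g\|_1$ is the spectral norm of the sequence $\widehat{g}$. A polynomial $P(z) = \sum_j P_jz^j$ is regarded as a function on $\T$ by putting $z = e(\theta)$, and it acts on sequences by
\[ (Pa)_k := \sum_j P_j a_{k-j}. \]
A \emph{filter} is a polynomial with constant term $1$. We shall often use the pair of Fourier transforms on $\R$
\[ \Lambda(x) := \max(1-|x|,0), \qquad \varsigma(x) := \Big(\frac{\sin \pi x}{\pi x}\Big)^2. \]

Throughout the paper we fix $A$ and put
\[ f(\theta) := 2f_A(2\pi\theta) = \sum_{k \in \Z} a_k e(k\theta). \]
The sequence $a$ is even, takes values in $\{0,1,2\}$ and has sum $2N$. Let $\Theta \subset \T$ be the set of points at which $f$ changes sign; its size is even. Let $d \geq |\Theta|$ be an integer larger than a suitable absolute constant, and put $\lambda := \log d$. We shall prove that
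\begin{equation}\label{goal}
\log N \ll d^{5/6}\lambda^4,
\end{equation}
which implies Theorem \ref{main}.

The letters $c$ and $C$ denote positive absolute constants, not necessarily the same at each occurrence. All implied constants are absolute too.

\section{Two estimates for the spectral norm}\label{sec3}

We need an upper bound and a lower bound. For the first, let $\delta(\theta)$ be the distance from $\theta$ to $\Theta$ (infinite if $\Theta$ is empty), and put $w_t := \min(1,\delta/t)$.

\begin{lemma}[The norm away from the sign changes]\label{upper}
If $\eta := d^{-20}$ then $\int |f|w_\eta \ll \sqrt{d}\,\lambda$.
\end{lemma}

\begin{proof}
Let $\sigma = \pm 1$ be locally constant on $\T \setminus \Theta$ with $\sigma f \geq 0$. If $w \geq 0$ is Lipschitz and vanishes on $\Theta$, then $\sigma w$ is Lipschitz. By Parseval's identity and Cauchy--Schwarz, for any $n \geq 1$,
\[ \int |f|w = \int f\sigma w \leq 2\sum_k |\widehat{\sigma w}(k)| \ll n^{1/2}\|w\|_2 + n^{-1/2}\|w'\|_2. \]
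For $w = w_{1/d}$ take $n = d$. For $t \leq 1/d$ the function $w = w_{t/2}-w_t$ is supported on a set of measure at most $2dt$ and has $|w'| \leq 2/t$; here take $n = 1/t$. In each case the bound is $O(\sqrt{d})$, and $w_\eta$ is dominated by a sum of $O(\lambda)$ such functions.
\end{proof}

The lower bound is the inequality of \cite{MPS}. We need to know that the mass it finds lies where the function is large. This is implicit in the original proof, which we recall.

\begin{lemma}[The McGehee--Pigno--Smith construction]\label{mps}
Let $G(t) = \sum_{l=1}^n c_le(k_lt)$ with integers $k_1 < \dots < k_n$, and let $H \geq 1$. Then
\[ \sum_l \frac{|c_l|}{l+H^2} \ll 1 + \int (|G|-H)_+. \]
\end{lemma}

\begin{proof}
Split the indices into consecutive blocks $I_0,I_1,\dots$ of sizes $n_j := 100^j\lceil H^2\rceil$, the last possibly shorter. Put
\[ F_j(t) := n_j^{-1}\sum_{l \in I_j} \sgn(c_l)e(k_lt), \]
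so that $|F_j| \leq 1$ and $\|F_j\|_2 \leq n_j^{-1/2}$. Choose $h_j$ with spectrum in $(-\infty,0]$, with $\Re h_j = |F_j|$ and with $\|h_j\|_2 \leq \sqrt{2}\|F_j\|_2$. Define
\[ F := \tfrac12 \sum_j F_j \exp\Big(-\sum_{i>j} h_i\Big). \]
Since $e^{-x}+x/2 \leq 1$ on $[0,1]$, induction on the number of blocks gives $|F| \leq 1$. Also $\|F\|_2 \leq 1/H$.

Let $l \in I_j$. The terms of $F$ with index less than $j$ have spectrum to the left of $k_l$. As $|e^{-h}-1| \leq |h|$ when $\Re h \geq 0$, we obtain
\[ \Big|\widehat{F}(k_l) - \frac{\sgn c_l}{2n_j}\Big| \leq \frac12\sum_{j' \geq j}\|F_{j'}\|_2\sum_{i>j'}\|h_i\|_2 \leq \frac{1}{10n_j}. \]
Since $n_j \ll l+H^2$, the sum in the statement is $O(\int |G||F|)$. Finally $\int |G||F| \leq \int(|G|-H)_+ + H\|F\|_1$.
\end{proof}

We shall apply this to blocks of coefficients. Given a trigonometric polynomial $g$ and a length $L \geq 1$, define the \emph{cells} of $g$ by
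\[ g_i(\theta) := \sum_k \Lambda(k/L-i)\,\widehat{g}(k)e(k\theta) \qquad (i \in \Z). \]

\begin{lemma}[Counting heavy cells]\label{cells}
Let $\gamma > 0$, $H \geq 1$ and $i_0 \in \R \cup \{\infty\}$. Call $i$ \emph{heavy} if $\|g_i\|_1 \geq \gamma$. Suppose that every $i \leq i_0$ with $g_i \neq 0$ lies within distance $5$ of a heavy index, and that there are $n$ heavy indices $i \leq i_0$. Then
\[ \gamma\log(1+n/H^2) \ll 1 + \int (|g|-H)_+. \]
\end{lemma}

\begin{proof}
By Poisson summation,
\[ G(\theta,t) := \sum_i g_i(\theta)e(it) = \sum_{m \in \Z} \varsigma(m+t)\,g\Big(\theta+\frac{m+t}{L}\Big), \]
where $e(it)$ is the character of integer frequency $i$. The weights $\varsigma(m+t)$ have sum $1$, so convexity gives $\iint (|G|-H)_+ \leq \int(|g|-H)_+$. Let $i_1 < i_2 < \cdots$ be the indices of the non-zero cells. Apply Lemma \ref{mps} in the variable $t$ and integrate over $\theta$, to get
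\[ \sum_l \frac{\|g_{i_l}\|_1}{l+H^2} \ll 1 + \int(|g|-H)_+. \]
For $j \leq n$, the $j$th heavy index is $i_l$ for some $l \leq 11(j+5)$. The result follows.
\end{proof}

\section{Periodicity outside a small set}\label{sec4}

Write $\varphi$ for Euler's function and $\mathcal{C}_m$ for the $m$th cyclotomic polynomial. The bound $\varphi(m) \gg m/\log 2m$ has the following consequence. If $\mathcal{O}$ is a set of positive integers with $\sum_{m \in \mathcal{O}}\varphi(m) \leq 2d\lambda^6$, then it has $O(\sqrt{d}\,\lambda^4)$ elements, and
\begin{equation}\label{lcm}
\max \mathcal{O} \leq d^2, \qquad \operatorname{lcm}\mathcal{O} \leq \exp(C\sqrt{d}\,\lambda^5).
\end{equation}

\begin{definition}[Exceptional periods]
An integer $m \leq d^3$ is \emph{exceptional} if $m=1$, or if at least $\varphi(m)/10\lambda$ of the reduced fractions $j/m \in \T$ lie within $d^{-10}$ of $\Theta$. Let $q$ be the least common multiple of the exceptional $m$. Let $\Pi$ be the least common multiple of the corresponding polynomials $1-z^m$, normalised so that $\Pi(0)=1$. The set of \emph{breaks} is
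\[ S := \{k \in \Z : (\Pi a)_k \neq 0\}. \]
\end{definition}

Distinct fractions with denominators at most $d^3$ differ by at least $d^{-6}$, so at most $d$ of them lie within $d^{-10}$ of $\Theta$. Hence the sum of $\varphi(m)$ over exceptional $m$ is $O(d\lambda)$. It follows that $\deg\Pi \ll d\lambda^2$ and that \eqref{lcm} applies to $q$. Note that $\Pi$ has integer coefficients and divides $1-z^q$. Put
\[ L := \lceil \exp(\sqrt{d}\,\lambda^6)\rceil, \qquad K := \exp(\sqrt{d}\,\lambda^7), \]
so that $q \leq K$. The aim of the section is to prove the following.

\begin{proposition}[There are few breaks]\label{few}
We have $|S| \leq K$.
\end{proposition}

Define
\[ R(z) := \prod_{\theta \in \Theta}(1-ze(-\theta)), \qquad P := R\Pi^2, \qquad n_0 := \deg P. \]
Then $P$ is a filter with all its zeros on the unit circle, and $n_0 \ll d\lambda^2$ is even. Up to a unimodular constant, $z^{-n_0/2}P$ is a real function on $\T$ which changes sign exactly on $\Theta$. Thus for some constant $\omega$ with $|\omega|=1$ we have
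\begin{equation}\label{positive}
p := |Pf| = \omega z^{-n_0/2}Pf.
\end{equation}

\begin{lemma}[The first filter]\label{first}
There is a filter $\Phi_0$ of degree at most $d^{25}$ such that $\chi := P\Phi_0^2$ has the following properties.
\begin{enumerate}
\item $\|\chi f\|_1 \leq M$, where $M := C_0\sqrt{d}\,\lambda$ and $C_0$ is absolute.
\item $|\chi(\theta)| \geq 1/4$ if $\theta$ is at distance at least $d^{-10}$ from all zeros of $P$.
\item There is a space $\mathcal{V}$ of sequences, of dimension at most $n_0$, such that for each $k \in \Z$ some $y \in \mathcal{V}$ satisfies
\[ (\chi a)_{k+t} = a_{k+t} + y_t + O(d^{-15}) \qquad (0 \leq t \leq d^2). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta = d^{-20}$ and $r = 1-\eta$, and consider $B(z) := P(z)/P(rz) = \sum_{j \geq 0} B_jz^j$. This is a product of $n_0$ factors of the form
\[ \frac{1-\xi}{1-r\xi} = 1-\eta\sum_{j \geq 1} r^{j-1}\xi^j, \]
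with $\xi$ a unimodular multiple of $z$. On the circle $|1-r\xi|^2 = \eta^2+r|1-\xi|^2$. It follows that $|B| \ll w_\eta$, and that $|B| \geq 1/2$ at the points described in (2). The series expansion gives
\[ \sum_{1 \leq j \leq d^2}|B_j| \leq (1+\eta d^2)^{n_0}-1 \leq d^{-15}. \]
Therefore, for $0 \leq t \leq d^2$,
\[ (Ba)_{k+t} = a_{k+t} + O(d^{-15}) + \sum_{i \geq 1} B_{t+i}a_{k-i}. \]
The sequence $(B_j)_{j \geq 1}$ satisfies the linear recurrence of order $n_0$ given by $P(rz)$. So does the last sum, as a function of $t \geq 0$, and we take $\mathcal{V}$ to be the space of solutions.

Let $\Phi_0$ be the Taylor polynomial of degree $d^{25}$ of $P(rz)^{-1/2}$. That function is bounded by $(2/\eta)^{n_0}$ on $|z| = 1+\eta/2$, so the omitted coefficients have absolute sum at most $\exp(-d^4)$. The coefficients of $P(z)$, $P(rz)$ and $P(rz)^{-1/2}$ have absolute sums at most $\exp(d^2)$. Hence $\frac12|B| \leq |\chi| \leq 2|B|$ on $\T$, and $\sum_j|\chi_j-B_j| \leq d^{-15}$. The three claims follow, the first by Lemma \ref{upper}.
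\end{proof}

The next lemma says that a stretch of $a$ is either exactly periodic or carries a definite amount of the norm of $\chi f$. Its first step is an argument with Hankel determinants in the tradition of Kronecker (compare \cite{Ca}), and its second uses a congruence familiar from Dobrowolski's work \cite{Do}.

\begin{lemma}[Small norm forces periodicity]\label{dich}
Let $I$ be an interval of length $3L$. Suppose that a trigonometric polynomial $h$ has $\widehat{h} = \chi a$ on $I$ and $\|h\|_1 \leq c_0/\lambda$, where $c_0$ is a small absolute constant. Then $S$ does not meet the middle third of $I$.
\end{lemma}

\begin{proof}
\emph{Step 1: a recurrence.} Put $W := \lceil d\lambda^4\rceil$ and $W' := \lceil d\lambda^6\rceil$. Form the matrix $(a_{k+t})$, with rows indexed by $0 \leq t < W'$ and columns by those $k$ for which $k,k+W' \in I$. We claim that its rank is less than $W$.

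Let $\mathbf{H}$ be a $W \times W$ submatrix. By Lemma \ref{first} (3), it is the sum of a matrix of rank at most $n_0$ and a matrix with entries $\widehat{h}(k+t)+O(d^{-15})$. Since $\widehat{h}(k+t) = \int h(\theta)e(-k\theta)e(-t\theta)\,d\theta$, the second matrix has trace norm at most $W\|h\|_1+O(W^2d^{-15}) \leq W/4$. So the $W-n_0$ smallest singular values of $\mathbf{H}$ have sum at most $W/4$, and the others are at most $2W$. By the inequality of arithmetic and geometric means,
\[ |\det\mathbf{H}| \leq (2W)^{n_0}\,2^{-W/2} < 1. \]
The determinant is an integer, so it vanishes. This proves the claim.

Choose fewer than $W$ columns spanning the column space. Since $(2W'+1)^W < 2^{W'}$, two vectors in $\{0,1\}^{W'}$ have the same inner products with all of them. Their difference gives a polynomial $Q$ of degree less than $W'$, with coefficients in $\{0,\pm1\}$ and $Q(0) \neq 0$, such that $Qa$ vanishes on $I$ except within $2W'$ of its ends.

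\emph{Step 2: a period.} Let $\ell$ be a prime with $2W' < \ell \leq d^2$; there are more than $W'$ of these. We have $Q(z^\ell) \equiv Q(z)^\ell \pmod{\ell}$, so the terms of $Q(z^\ell)a$ are divisible by $\ell$ on $I$, except within $d^4$ of its ends. They have modulus at most $2W'$, so they are zero there.

Let $Q_0$ be the greatest common divisor of $Q$ and all these $Q(z^\ell)$. By B\'ezout's identity, $Q_0a$ vanishes on $I$ except within $d^7$ of its ends. If $\zeta$ is a root of $Q_0$ then $\zeta \neq 0$ and every $\zeta^\ell$ is a root of $Q$. Two of these powers coincide, so $\zeta$ is a root of unity. As $Q_0$ is rational and has degree less than $W'$, \eqref{lcm} applies to the orders of its roots. Let $q'$ be their least common multiple.

Now $Q_0$ divides $(1-z^{q'})^{W'}$, and $q'W' \leq L/100$. Let $I'$ be $I$ with a length $L/4$ removed from each end. On each residue class modulo $q'$ in $I'$, the sequence $a$ is a polynomial of degree less than $W'$. It takes at most three values at more than $3W'$ points, so it is constant. Thus $a$ agrees on $I'$ with a $q'$-periodic integer sequence
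\[ \tilde{a}_k = \sum_{\alpha \in q'^{-1}\Z/\Z} c(\alpha)e(-k\alpha). \]
Here $|c(\alpha)| \leq 2$. Also $Q_0\tilde{a} = 0$, so every $\alpha$ with $c(\alpha) \neq 0$ has order at most $d^2$.

\emph{Step 3: the period is exceptional.} The Fourier coefficients of $h$ and of the measure $\sum_\alpha c(\alpha)\chi(\alpha)\delta_\alpha$ agree on an interval of length more than $2q'$. The functions $|q'^{-1}\sum_{0 \leq t<q'}e(t(\theta-\alpha))|^2$ have degree less than $q'$ and sum $1$. Each equals $1$ at its own $\alpha$ and $0$ at the others. Testing against a modulated combination of them with unimodular coefficients gives
\begin{equation}\label{atoms}
\sum_\alpha |c(\alpha)\chi(\alpha)| \leq \|h\|_1.
\end{equation}

It is enough to show that $\Pi\tilde{a} = 0$, so suppose not. Say that $m$ \emph{occurs} if $c(\alpha) \neq 0$ for some $\alpha$ of order $m$, and take the largest occurring $m$ with $\mathcal{C}_m \nmid \Pi$. Then $m$ is not exceptional. No proper multiple $m'$ of $m$ occurs, because $\mathcal{C}_{m'} \mid \Pi$ would imply $\mathcal{C}_m \mid \Pi$.

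Let $U$ be the product of the $\mathcal{C}_{m'}$ over those occurring $m'$ which do not divide $m$. Then $U\tilde{a}$ is an integer sequence of period $m$. So, as $\alpha$ runs over the points of order $m$, the numbers $m\,c(\alpha)U(e(\alpha))$ are the conjugates of a non-zero algebraic integer. Moreover $U(e(\alpha))$ is a unit. Indeed, if neither of $m,m'$ divides the other, then the quotient $\xi$ of roots of unity of these orders has order divisible by two distinct primes, and so $1-\xi$ is a unit. We conclude that
\[ \prod_{\alpha \text{ of order } m}|m\,c(\alpha)| \geq 1. \]
Fewer than $\varphi(m)/10\lambda$ of these $\alpha$ lie within $d^{-10}$ of $\Theta$, and each contributes at most $2d^2 \leq e^{3\lambda}$ to the product. For the remaining $\alpha$, the geometric mean of $|m\,c(\alpha)|$ is therefore at least $1/e$. These $\alpha$ are also at distance at least $d^{-6}$ from the zeros of $\Pi$, so $|\chi(\alpha)| \geq 1/4$. The left-hand side of \eqref{atoms} is thus $\gg \varphi(m)/m \gg 1/\lambda$. This is a contradiction if $c_0$ is small.
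\end{proof}

\emph{Proof of Proposition \ref{few}.} Let $g := \chi f$ and form its cells of length $L$, with $\gamma := c_0/4\lambda$. Suppose that $S$ meets $[iL,(i+1)L]$. The polynomial $g_{i-1}+g_i+g_{i+1}+g_{i+2}$ has the same coefficients as $g$ on $[(i-1)L,(i+2)L]$, so by Lemma \ref{dich} one of these four cells is heavy.

Since $\Pi$ divides $\chi$, the sequence $\widehat{g}$ is supported on $S+[0,d^{26}]$. Hence every non-zero cell is within distance $5$ of a heavy one. Lemma \ref{cells} with $H=1$ shows that there are at most $\exp(C\lambda M)$ heavy cells, and so $|S| \ll L\exp(C\lambda M)$. \qed

\section{Filters and the norm decrement}\label{sec5}

For $X \geq d^{25}$ put
\[ E(X) := \min\big\{\|P\Phi^2f\|_1 : \Phi \text{ a filter of degree at most } X\big\}. \]
The norm here is $\int p|\Phi|^2$, and the minimum is attained. The function $E$ is non-increasing, and $0 \leq E(X) \leq M$ by Lemma \ref{first}.

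\begin{definition}[Starts and clusters]
A break $k \in S$ is a \emph{$Y$-start} if $S \cap [k-Y,k)$ is empty. The \emph{$Y$-clusters} are the sets obtained by cutting $S$ just before each $Y$-start.
\end{definition}

Throughout this section $\Phi$ attains $E(X)$ and $g := P\Phi^2f$. The sequence $\widehat{g}$ is obtained from $\Pi a$ by applying the filter $R\Pi\Phi^2$, which has degree at most $3X$. This gives the integrality on which everything rests:
\begin{equation}\label{lead}
\begin{gathered}
\widehat{g} \text{ is supported on } S+[0,3X],\\
\widehat{g}(k) = (\Pi a)_k \in \Z\setminus\{0\} \text{ at every $3X$-start } k.
\end{gathered}
\end{equation}

\begin{lemma}[Removing a small set]\label{weight}
If $h$ is a trigonometric polynomial of degree at most $X'$ with $0 \leq h \leq 1$, then
\[ E(X+X') \leq E(X) - \tfrac12\int |g|h + 2M\int h. \]
\end{lemma}

\begin{proof}
By the Fej\'er--Riesz theorem, $1-h/2 = |\Psi|^2$ for a polynomial $\Psi$ of degree at most $X'$ with no zeros in the closed disc. Then
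\[ |\Psi(0)|^{-2} = \exp\Big(-\int\log(1-h/2)\Big) \leq \exp\Big(\int h\Big) \leq 1+2\int h. \]
Now use the filter $\Phi\Psi/\Psi(0)$.
\end{proof}

\begin{lemma}[Decrement from a test function]\label{test}
Let $X' \geq X$. Suppose that $\tau$ has spectrum in an interval of length $X'$, and that $\|\tau\|_\infty \leq 1$ and $\|\tau\|_2 \leq 1/d$. Then
\[ E(d^4X') \leq E(X) - \tfrac12\Big|\int g\overline{\tau}\Big| + \tfrac14. \]
\end{lemma}

\begin{proof}
By Bernstein's inequality, $|\tau|$ has Lipschitz constant $O(X')$. Let $h$ be its Fej\'er mean of degree $\lceil d^3X'\rceil$. Then $0 \leq h \leq 1$ and $\int h \leq 1/d$, and $h$ differs from $|\tau|$ by $O(\lambda/d^3)$ uniformly. Apply Lemma \ref{weight}, noting that $M/d$ is small.
\end{proof}

This lemma applies to $d^2$ starts in any position. If the starts are near the origin then $M$ of them suffice, because we can also use the positivity of $p$. The first case of the proof below is a version of Szeg\H{o}'s recursion; a similar recursion underlies Fournier's approach \cite{Fo} to Paley's theorem on lacunary coefficients.

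\begin{lemma}[Decrement near the origin]\label{origin}
If $[3X,X']$ contains at least $M$ $3X$-starts, then $E(2X') \leq E(X)-1/8$.
\end{lemma}

\begin{proof}
Let $\tau$ be the average of $\sgn(\widehat{g}(k))e(k\theta)$ over these starts. Then $|\tau| \leq 1$ and $\int|\tau|^2 \leq 1/M$, and $\int g\overline{\tau} \geq 1$ by \eqref{lead}. Put $\beta := \int |g||\tau|^2$.

Suppose that $\beta \leq 8$, and let $\tau_1 := \omega z^{-n_0/2}\tau$. By \eqref{positive} we have $\int p\Phi^2\overline{\tau_1} = \int g\overline{\tau}$. The spectrum of $\tau_1\overline{\Phi}$ lies in $[1,X']$, so $\Psi := \Phi-\frac18\tau_1\overline{\Phi}$ is a filter of degree at most $X'$. It satisfies
\[ \int p|\Psi|^2 = E(X) - \tfrac14\int g\overline{\tau} + \tfrac{1}{64}\beta \leq E(X)-\tfrac18. \]
If instead $\beta > 8$, then Lemma \ref{weight} with $h = |\tau|^2$ gives a decrement of at least $2$.
\end{proof}

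\section{Behaviour near the origin}\label{sec6}

This section is independent of the previous three. It concerns sequences which, seen at a coarse resolution, are step functions. We show that if such a sequence has few steps near the origin over a long range of scales, then its transform has many sign changes.

\begin{proposition}[Step functions need many steps]\label{steps}
Let $1 \leq Y < X$ and $1 \leq s \leq d^2$. Let $b : \Z \to [0,2]$ be even and finitely supported, and suppose that $F(\theta) := \sum_k b_ke(k\theta)$ has at most $d$ sign changes. Let $C_i \subset \R$ be finitely many disjoint closed intervals, each of length at most $Y$, such that:
\begin{enumerate}
\item $b_k = b_{k+1}$ whenever $k+\frac12 \notin \bigcup C_i$, and $b_k \in \{0\}\cup[d^{-2},2]$ whenever $k \notin \bigcup C_i$;
\item every interval of length $X$ meets at most $d^2$ of the $C_i$, and $[Y,X]$ meets at most $s$ of them;
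\item $b$ is a non-zero constant on some interval of length $X$.
\end{enumerate}
Then $\log(X/Y) \ll s^{2/3}\lambda^2$.
\end{proposition}

We keep these hypotheses for the rest of the section. The measure $\nu := \sum_k (b_k-b_{k+1})\delta_{k+1/2}$ is odd and is supported on $\bigcup C_i$, and
\[ \int e(y\theta)\,d\nu(y) = \sqrt{-1}\,\Sigma(\theta), \qquad \text{where } \Sigma(\theta) := 2\sin(\pi\theta)F(\theta). \]
Let $x_i$ be the right endpoint of $C_i$, and let $J_i := \nu(C_i)$ be the \emph{jump} there. Every interval has $\nu$-measure at most $2$ in modulus. So $|J_i| \leq 2$, and integration by parts gives, for Lipschitz $w$,
\begin{equation}\label{parts}
\Big|\int w\,d\nu - \sum_i J_iw(x_i)\Big| \leq 2Y\sum_i \sup_{C_i}|w'|.
\end{equation}
Both $\varsigma(x)$ and $\varsigma'(x)$ are $O((1+x^2)^{-1})$. By hypothesis (2),
\begin{equation}\label{sparse}
\sum_i \big(1+(x_i-x)^2/X^2\big)^{-1} \ll d^2 \qquad \text{for all } x \in \R.
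\end{equation}

Put $\rho := d^{20}$, and call $V$ \emph{admissible} if $\rho^4Y \leq V \leq X/\rho^4$. Define
\[ G_x(\theta) := \sum_i J_i\,\varsigma\Big(\frac{x_i-x}{X}\Big)e(x_i\theta), \qquad \mu(V) := \sup_x\, V\int_{1/V}^{2/V}|G_x(\theta)|\,d\theta. \]
By \eqref{sparse}, both $|G_x|$ and $\mu(V)$ are $O(d^2)$. We think of $\mu(V)$ as the mass at scale $V$. The first lemma is where the gap between $0$ and the other values of $b$ is used.

\begin{lemma}[There is mass at every scale]\label{mass}
If $\rho^5Y \leq V \leq X/\rho^5$, then $\mu(V') \geq d^{-10}$ for some $V' \in [V/\rho,\rho V]$.
\end{lemma}

\begin{proof}
Every interval of length $V$ contains a subinterval of length $V/2d^2$ which misses all the $C_i$. On it $b$ is constant, and is either $0$ or at least $d^{-2}$. Start in the interval given by hypothesis (3) and move to the right in steps of length $V$. As $b$ is eventually zero, we find two such subintervals, with midpoints $x < x' \leq x+2V$, on which the values of $b$ differ by at least $d^{-2}$.

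Let $\xi$ be the trapezium function which equals $1$ on $[x,x']$ and falls to zero over a length $V/4d^2$ on each side. Then $|\sum_i J_i\xi(x_i)| \geq d^{-2}$. On the support of $\xi$ we have $\varsigma((y-x)/X) = 1+O(\rho^{-10})$, and so
\[ \Big|\int_\R G_x(\theta)\widehat{\xi}(\theta)\,d\theta\Big| \geq \tfrac12d^{-2}. \]
Now $|\widehat{\xi}(\theta)| \ll \min(V,d^2/V\theta^2)$, so the ranges $|\theta| \leq d^{-5}/V$ and $|\theta| \geq d^7/V$ contribute $O(d^{-3})$. As $|G_x|$ is even,
\[ V\int_{d^{-5}/V}^{d^7/V}|G_x(\theta)|\,d\theta \gg d^{-2}. \]
If the conclusion failed, then summing over dyadic intervals would bound the left-hand side by $O(d^{-3})$.
\end{proof}

Next we use the hypothesis on sign changes to show that the mass at scale $V$ is paid for by a jump at distance about $V$ from the origin. That jump remains visible at most smaller scales. Fix a smooth $\psi \geq 0$ supported on $[1,2]$ with $\int\psi = 1$, and put
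\[ \Gamma(V_0,y) := V_0\int_\R G_0(\theta)\psi(V_0\theta)e(-y\theta)\,d\theta. \]
Let $\mathcal{R}(V) := [V/\rho^2,\rho^3V]$, and let $s(V)$ be the number of $x_i$ in $\mathcal{R}(V)$. Say that $V_0$ is \emph{clean for $V$} if no two consecutive points $x_i$ in $\mathcal{R}(V)$ differ by an amount in $[V_0/\rho,\rho V_0]$.

\begin{lemma}[Mass comes from jumps]\label{jump}
Let $V_0$ and $V$ be admissible, with $V_0 \leq V/\rho^6$. Suppose that $\mu(V) \geq d^{-10}$ and that $V_0$ is clean for $V$. Then $s(V) \geq 1$, and there is $y \in [V/\rho,\rho^2V]$ with
\[ |\Gamma(V_0,y)| \gg \mu(V)/s(V). \]
\end{lemma}

\begin{proof}
Write $\kappa_U(t) := U\Lambda(Ut)$, a probability density supported on $[-1/U,1/U]$. For $0 \leq \theta \leq 3/V$, \eqref{parts} and \eqref{sparse} give
\[ |G_x(\theta)| = \Big|\int \Sigma(\theta+t)e(-xt)\kappa_X(t)\,d t\Big| + O(d^2/\rho) \leq (|\Sigma|*\kappa_X)(\theta) + O(d^2/\rho). \]
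Let $\Omega$ be the set of $\theta \in [1/V,2/V]$ at distance more than $3/\rho V$ from all sign changes of $F$. The rest of $[1/V,2/V]$ contributes $O(d^3/\rho)$ to $\mu(V)$. Let $\Omega_1$ and $\Omega_2$ be the neighbourhoods of $\Omega$ of radii $1/\rho V$ and $2/\rho V$. Then
\[ \int_\Omega |\Sigma|*\kappa_X \leq \int_{\Omega_1}|\Sigma| \leq \int_{\Omega_2}|\Sigma|*\kappa_{\rho V} = \int_{\Omega_2}|\Sigma*\kappa_{\rho V}|, \]
where the equality holds because $\Sigma$ has constant sign within $1/\rho V$ of each point of $\Omega_2$.

Since $\nu$ is odd, $|\Sigma*\kappa_{\rho V}(\theta)| = 2|\int w\,d\nu|$, where
\[ w(y) := 1_{y>0}\,\varsigma(y/\rho V)\sin(2\pi y\theta). \]
All the errors so far are $O(d^{-17})$, while $\mu(V) \geq d^{-10}$. Using \eqref{parts} once more, we find $\theta \in (0,3/V]$ for which
\begin{equation}\label{paid}
\Big|\sum_i J_iw(x_i)\Big| \gg \mu(V).
\end{equation}
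The function $w$ is bounded by $1$ and has Lipschitz constant $O(1/V)$. It is $O(1/\rho)$ outside $[V/\rho,\rho^2V]$, and the $x_i$ outside $\mathcal{R}(V)$ contribute $O(d^2/\rho)$ to \eqref{paid}.

Divide the $x_i$ in $\mathcal{R}(V)$ into groups by cutting at every difference larger than $\rho V_0$. As $V_0$ is clean, each group has diameter at most $d^2V_0/\rho$. In \eqref{paid} we may therefore move each point to the first point of its group, and then discard the groups whose first point is outside $[V/\rho,\rho^2V]$, at a total cost of $O(d^{-16})$. At most $s(V)$ groups remain. So one of them, with first point $y$ say, has total jump $J$ with $|J| \gg \mu(V)/s(V) \geq d^{-12}$.

Finally,
\[ \Gamma(V_0,y) = \sum_i J_i\,\varsigma(x_i/X)\,\widehat{\psi}\Big(\frac{y-x_i}{V_0}\Big). \]
For $x_i$ in the chosen group, the coefficient of $J_i$ is $1+O(d^2/\rho)$. Every other $x_i$ is at distance at least $\rho V_0$ from $y$, so the value of $\widehat{\psi}$ is $O(1/\rho)$. By \eqref{sparse}, $\Gamma(V_0,y) = J+O(d^{-16})$.
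\end{proof}

Conversely, many visible jumps require a large mass. This is the argument of Chang's lemma \cite{Ch}, by way of Rudin's inequality \cite{Ru}.

\begin{lemma}[Many jumps need mass]\label{chang}
Let $V_0$ be admissible and $n \leq d^2$. Suppose that $y_1 \geq \rho V_0$ and that $y_{l+1} \geq 3y_l$ for $1 \leq l < n$. Then
\[ \sum_{l=1}^n|\Gamma(V_0,y_l)| \ll \sqrt{n\lambda}\,\mu(V_0) + d^{-50}. \]
\end{lemma}

\begin{proof}
For suitable unimodular $\omega_l$, the left-hand side is at most $\int|G_0||Q|\,dm$, where $Q(\theta) := \sum_l\omega_le(-y_l\theta)$ and $dm := V_0\psi(V_0\theta)\,d\theta$. The measure $m$ is at most a constant multiple of the probability measure $dm' := \frac14V_0\,\varsigma(V_0\theta/4)\,d\theta$, whose Fourier transform is supported on $[-V_0/4,V_0/4]$.

Every non-trivial sum of the $y_l$ with coefficients in $\{0,\pm1\}$ exceeds $V_0$ in modulus. Using $e^{tx} \leq \cosh t+x\sinh t$ for $|x| \leq 1$ and expanding the product, we get
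\[ \int\exp(t\Re Q)\,dm' \leq (\cosh t)^n \leq \exp(nt^2/2) \]
for all real $t$. The same holds for the imaginary part. Hence the set on which $|Q| > 20\sqrt{n\lambda}$ has $m$-measure $O(d^{-100})$. On this set we use $|G_0||Q| \ll d^4$, and off it we use $\int|G_0|\,dm \ll \mu(V_0)$.
\end{proof}

\emph{Proof of Proposition \ref{steps}.} Let $\kappa := \lfloor\log(X/Y)/8\log\rho\rfloor-1$. It is enough to show that $\kappa \ll s^{2/3}\lambda$, so we may assume that $\kappa \geq C\lambda$ for a large $C$.

For $1 \leq l \leq \kappa$, Lemma \ref{mass} gives $V_l \in [\rho^{8l-1}Y,\rho^{8l+1}Y]$ with $\mu(V_l) \geq d^{-10}$. These scales are admissible, and $V_{l+1} \geq \rho^6V_l$. The ranges $\mathcal{R}(V_l)$ are disjoint subsets of $[Y,X]$, so at least half of the $l$ have $s(V_l) \leq 2s/\kappa$. The values $\mu(V_l)$ lie in $O(\lambda)$ dyadic intervals. We may therefore find $\mu \geq d^{-10}$ and two sets of indices $\mathcal{L}_1,\mathcal{L}_2$, of the same size $n_1 \gg \kappa/\lambda$, such that all of $\mathcal{L}_1$ precedes all of $\mathcal{L}_2$ and
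\[ \mu \leq \mu(V_l) \leq 2\mu, \qquad s(V_l) \leq 2s/\kappa \qquad (l \in \mathcal{L}_1\cup\mathcal{L}_2). \]

If $2s/\kappa > n_1/2$ then $\kappa^2 \ll s\lambda$ and we are done, so suppose not. For each $l \in \mathcal{L}_2$, at most $s(V_l) \leq n_1/2$ of the scales indexed by $\mathcal{L}_1$ fail to be clean for $V_l$. Hence one of those scales, $V_0$ say, is clean for $n \geq n_1/2$ of the $V_l$ with $l \in \mathcal{L}_2$.

Lemma \ref{jump} now supplies $n$ points $y_l$ with $|\Gamma(V_0,y_l)| \gg \mu\kappa/s$. It also shows that $n \leq s$. These points satisfy the hypotheses of Lemma \ref{chang}, and so
\[ n\mu\kappa/s \ll \sqrt{n\lambda}\,\mu. \]
Since $n \gg \kappa/\lambda$, this gives $\kappa^3 \ll s^2\lambda^2$. \qed

\section{The main argument}\label{sec7}

The next lemma is the inductive step. It says that in any range of scales either the breaks are few and tightly grouped, or the norm $E$ goes down.

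\begin{lemma}[Inductive step]\label{step}
Let $Y \geq K^3$ and $T \geq \lambda^3$, and put $Y' := e^TY$ and $Y'' := e^{2T}Y$. Then one of the following alternatives holds:
\begin{enumerate}
\item every $Y$-cluster has diameter less than $Y'$, every interval of length $Y''$ contains fewer than $d^2$ $Y$-starts, and $[Y,Y'']$ contains fewer than $M$ of them;
\item $E(d^4Y'') \leq E(Y/3)-1/8$;
\item $E(Y'') \leq E(Y/K^2)-cT/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $[Y,Y'']$ contains at least $M$ $Y$-starts, then (2) holds by Lemma \ref{origin} with $X = Y/3$. Suppose that some interval of length $Y''$ contains $d^2$ of them. With the same $X$, let $\tau$ be the average of $\sgn(\widehat{g}(k))e(k\theta)$ over these $d^2$ starts. Then (2) follows from \eqref{lead} and Lemma \ref{test}.

We may therefore assume that neither of these things happens, and that some $Y$-cluster has diameter at least $Y'$. We shall deduce (3).

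Let $V := Y'/d^3$, and let $k_0$ be the first element of the $V$-cluster containing the given cluster. Then $S$ misses $[k_0-V,k_0)$, and all gaps of $S$ in $[k_0,k_0+Y']$ have length at most $V$. Fewer than $d^2$ of these gaps are longer than $Y$, and together they have length at most $Y'/d$. So most of $[k_0,k_0+Y'/2]$ is within distance $Y$ of $S\cap[k_0,\infty)$.

Let $X := Y/K^2$, let $\Phi$ attain $E(X)$, and put $g := P\Phi^2f$. Let $\xi$ be the trapezium function which equals $1$ on $[k_0,k_0+Y']$ and falls to zero over a length $V/2$ on each side. Its Fourier transform has $L^1$-norm $O(\log(Y'/V)) = O(\lambda)$. Hence the Fourier multiplier $\xi$ has norm $O(\lambda)$ on both $L^1(\T)$ and $L^\infty(\T)$. Let $g'$ be the result of applying it to $g$. By \eqref{lead}, $\widehat{g'}$ vanishes to the left of $k_0$, and it agrees with $\widehat{g}$ on $[k_0,k_0+Y']$.

Form the cells of $g'$ of length $Y$, and take $\gamma = 1/2$ and $i_0 = (k_0+3Y'/4)/Y$. By Proposition \ref{few}, every break $k \geq k_0$ lies at most $3XK \leq Y/2$ to the right of a $3X$-start $k' \geq k_0$. If $k' \leq k_0+Y'$ then $|\widehat{g'}(k')| \geq 1$, so the index nearest to $k'/Y$ is heavy. It follows that every non-zero cell with $i \leq i_0$ is within distance $5$ of a heavy one, and that there are $\gg Y'/Y = e^T$ heavy indices $i \leq i_0$. Lemma \ref{cells} with $H = d^3$ gives
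\[ \int_{|g'|>d^3}|g'| \gg T. \]

Let $\tau_0$ equal $\sgn g'$ where $|g'| > d^3$, and $0$ elsewhere. Then $\|\tau_0\|_2^2 \leq \|g'\|_1/d^3 \ll \lambda M/d^3$, so $\|\tau_0\|_2 \leq 1/d$. Let $\tau$ be obtained by applying the multiplier $\xi$ to $\tau_0$ and dividing by $C\lambda$. Then $\tau$ satisfies the hypotheses of Lemma \ref{test} with $X' = 2Y'$, and
\[ \int g\overline{\tau} = \frac{1}{C\lambda}\int g'\overline{\tau_0} \gg T/\lambda. \]
Since $2d^4Y' \leq Y''$ and $T/\lambda$ is large, (3) follows.
\end{proof}

\emph{Proof of Theorem \ref{main}.} Let $T := C_1M^{2/3}\lambda^2$, where $C_1$ is a large absolute constant, and put $Y_j := K^3e^{jT}$. Apply Lemma \ref{step} with $Y = Y_j$ for each integer $0 \leq j \leq 100M$.

Recall that $E$ is non-increasing and takes values in $[0,M]$. Alternative (2) implies that $E(Y_{j+3}/3) \leq E(Y_j/3)-1/8$, so it holds for at most $24M$ values of $j$. The intervals $[Y_j/K^2,Y_{j+2}]$ in alternative (3) are disjoint for values of $j$ differing by more than $2+2T^{-1}\log K$. So the number of $j$ for which (3) holds is
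\[ \ll \Big(1+\frac{\log K}{T}\Big)\frac{M\lambda}{T} \ll d^{1/3}\lambda^C, \]
which is less than $M$. Hence (1) holds for some $j \leq 100M$. Fix such a $j$.

We now average over the period. Let $b$ be the coefficient sequence of
\[ F(\theta) := f(\theta)\,\Big|\frac1q\sum_{0 \leq t<q}e(t\theta)\Big|^2. \]
Then $b$ is even and takes values in $[0,2]$, and $F$ has the same sign changes as $f$.

Let $I$ be an interval of integers which misses $S$. On $I$ the sequence $a$ agrees with a sequence $\tilde{a}$ on $\Z$ satisfying $\Pi\tilde{a} = 0$, and $\tilde{a}$ has period $q$. If $[k-q,k+q] \subset I$, then $\tilde{a}$ takes values in $\{0,1,2\}$ and $b_k$ is its mean. A non-zero solution of $\Pi\tilde{a} = 0$ cannot have $\deg\Pi$ consecutive zeros. So this mean is either $0$ or at least $1/\deg\Pi \geq d^{-2}$.

Let the $C_i$ be the convex hulls of the $Y_j$-clusters, extended by $q+1$ on each side. They are disjoint, since $Y_j \geq K^3$ and $q \leq K$. By the previous paragraph and alternative (1), they satisfy hypotheses (1) and (2) of Proposition \ref{steps} with
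\[ Y = 2Y_{j+1}, \qquad X = \tfrac12Y_{j+2}, \qquad s = M. \]
But $\log(X/Y) = T-\log 4$, which contradicts the conclusion of that proposition if $C_1$ is large enough. So hypothesis (3) must fail. This means that $a$ vanishes identically on every interval which misses $S$ and has length at least $X+2q+2$.

The complement of $S$ consists of at most $K+1$ intervals. Therefore
\[ 2N = \sum_k a_k \ll K(X+q), \]
and so
\[ \log N \ll \log K + MT \ll d^{5/6}\lambda^{11/3}. \]
This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\section{Concluding remarks}

The exponent $6/5$ is the product of two losses. The induction has $M \approx \sqrt{d}$ steps, and each step uses a range of about $M^{2/3}$ dyadic scales, the exponent $2/3$ being the one in Proposition \ref{steps}. If that exponent could be lowered to $1/2$, then the argument of \S\ref{sec7} would give $Z(N) \geq (\log N)^{4/3-o(1)}$.

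It cannot be lowered past $1/3$. Belov and Konyagin \cite{BK} constructed non-negative cosine polynomials of degree $n$ whose coefficients are non-increasing positive integers of size $O(\log^3 n)$. After rescaling, their coefficients form a step function with $O(\log^3 n)$ steps whose transform has no sign changes at all. A lower bound for $Z(N)$ growing faster than every power of $\log N$ is therefore beyond the reach of the argument given here.

\end{document}
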